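\documentclass[11pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\be}{\mathbf e}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ini}{in}

\begin{document}

\title[The second largest weighted volume]{The quadric and $\PP^1\times\PP^{n-1}$ have the second largest weighted volume among all Fano manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The weighted volume of a Fano manifold equals its degree in the K\"ahler-Einstein case and controls Perelman's entropy in general. We prove that it is at most $2n^n$ for every $n$-dimensional Fano manifold other than $\PP^n$, with equality only for the quadric and $\PP^1\times\PP^{n-1}$. No torus action, canonical metric or stability is assumed. We also show that products of projective spaces are the unique maximizers among iterated fibrations with given fiber dimensions.
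\end{abstract}
\maketitle

Let $X$ be a Fano manifold of dimension $n$. Its \emph{degree} $c_1(X)^n$ may be far larger than that of $\PP^n$, but Berman and Berndtsson \cite{BB} proved that
\[
c_1(X)^n\le (n+1)^n
\]
if $X$ is toric and K\"ahler-Einstein. Fujita \cite{F1} removed the toric assumption, and Li and Miao \cite{LM} lowered the bound to $2n^n$ for K-semistable $X\not\cong\PP^n$. In this note we put the last inequality in a form which holds on every Fano manifold.

Write $dd^c=\frac{i}{2\pi}\partial\bar\partial$. A volume form $\mu$, locally equal to $e^{-\phi}dV$, has Ricci form $\Ric\mu=dd^c\phi$. Each K\"ahler form $\omega\in c_1(X)$ is the Ricci form of a unique volume form $\mu_\omega$ of mass one. We define the \emph{weighted volume} of $X$ by
\[
\cV(X):=\sup_{\omega\in c_1(X)}\cV(\omega),\qquad
\cV(\omega):=\exp\int_X\log\frac{\omega^n}{\mu_\omega}\,d\mu_\omega .
\]
By Jensen's inequality $\cV(\omega)\le c_1(X)^n$, with equality exactly when $\omega$ is K\"ahler-Einstein. So the weighted volume of a K\"ahler-Einstein manifold is its degree. In general $\log(c_1(X)^n/\cV(\omega))$ is the $H$-functional studied in \cite{He,DS}.

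\begin{thm}\label{gap}
Let $X$ be any $n$-dimensional Fano manifold other than $\PP^n$. Then
\[
\cV(X)\le 2n^n,
\]
with equality if and only if $X$ is a smooth quadric or $\PP^1\times\PP^{n-1}$.
\end{thm}

Here are three consequences which can be stated without reference to $\cV$.

\begin{cor}\label{cor}
Let $X\not\cong\PP^n$ be an $n$-dimensional Fano manifold.
\begin{enumerate}
\item[(a)] If a K\"ahler form $\omega$, in any class, satisfies $\Ric\omega+dd^cf\ge\omega$, where $f$ is smooth and normalized by $\int_X fe^{-f}\omega^n=0$, then $\int_Xe^{-f}\omega^n\le 2n^n$.
\item[(b)] Perelman's entropy of any K\"ahler metric $g$ whose class is proportional to $c_1(X)$ satisfies $e^{\nu(g)}\le 2n^n/(n!\,e^n)$. In particular this bounds the Gaussian density of every compact shrinking K\"ahler-Ricci soliton other than $\PP^n$.
\item[(c)] If $X$ is toric with anticanonical polytope $P$, then, wherever the barycenter of $P$ lies,
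\[
\min_{\xi\in\R^n}\int_Pe^{-\langle\xi,x\rangle}dx\le 2n^n/n! .
\]
\end{enumerate}
\end{cor}

All three bounds are attained on $\PP^1\times\PP^{n-1}$. The case $f=0$ of (a) is the volume gap of Li, Miao and Zhang \cite{LMZ}, which refines \cite{Z}. A Fujita type bound for weighted solitons appears in \cite{ALL}.

The idea of the proof is to find a substitute for K-semistability, which says that the average vanishing order of a basis of $H^0(X,-kK_X)$ is small. On an arbitrary $X$ this remains true for a \emph{weighted} average over bases adapted to a certain flag, and the entropy of the weights dominates $\cV(X)$. This step is a finite dimensional version of the theory of optimal degenerations \cite{DS,HL,BLXZ}; compare also \cite{Hi}. Nothing is known about the flag. But along a \emph{general} member of a family of subvarieties one can differentiate sections, as in \cite{EKL}, and this forces the weights to increase with the vanishing order. Uniform weights are then the worst case. We apply this to the weighted blow-up of a minimal rational curve introduced by Li and Miao. Their work also enters for curves of degree $n$ and in identifying the extremal manifolds, once these have been shown to be K-semistable.

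\subsubsection*{Generalizations}

The method gives a sharp bound for every partition of $n$.

\begin{thm}\label{tower}
Let $X$ be a Fano manifold and let $X=X_0\to X_1\to\dots\to X_s=\{\mathrm{pt}\}$ be surjective morphisms with connected fibers between irreducible projective varieties, with $n_i:=\dim X_{i-1}-\dim X_i>0$. Then
\[
\cV(X)\le n!\prod_{i=1}^s\frac{(n_i+1)^{n_i}}{n_i!},
\]
with equality if and only if $X\cong\PP^{n_1}\times\dots\times\PP^{n_s}$.
\end{thm}

When $X$ is K\"ahler-Einstein this is a bound on the degree. The closest earlier result, \cite[Theorem 1.4]{LM}, bounds the degree of a K-semistable $X$ in terms of that of a fiber. It cannot be iterated, since the fiber may be unstable, as for the blow-up of $\PP^3$ in two disjoint lines, fibered over $\PP^1$.

We will also see that if $X$ has a minimal rational curve of anticanonical degree $d\le n$, then $\cV(X)$ is less than $4/e$ times the degree of $\PP^{d-1}\times\PP^{n-d+1}$. We do not determine the best constant in this last estimate.

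\subsection{Proof of the theorems}

Put $w_m:=(m+1)^m/m!$. In section \ref{sBL} we attach a number $W(X)$ to each Fano manifold, with $W(\mathrm{pt})=1$, and prove the Berezin-Lieb type inequality
\[
\text{(B-L)}\qquad \cV(X)\le n!\,W(X)\le c_1(X)^n .
\]
We also show there that \emph{$X$ is K-semistable if $n!\,W(X)=c_1(X)^n$.}

Next, let $\cU\to B$ be a smooth projective morphism with connected fibers onto a smooth variety of dimension $m\ge1$, and suppose that there is an \'etale morphism $\cU\to X$. The fibers are then Fano. In section \ref{sF} we prove, for a very general fiber $F$, the fibration inequality
\[
\text{(F)}\qquad W(X)\le w_m\,W(F),
\]
with the following supplement: \emph{if $W(X)=w_m\,c_1(F)^{n-m}/(n-m)!$, then $n!\,W(X)=c_1(X)^n$.}

Finally, a morphism $f:\PP^1\to X$ is a \emph{minimal rational curve of degree $d$} if
\[
f^*T_X\cong\cO(2)\oplus\cO(1)^{d-2}\oplus\cO^{m},\qquad m=n-d+1.
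\]
Such an $f$ is an immersion. In section \ref{sRC} we prove that its existence implies
\[
\text{(R-C)}\qquad
\begin{cases}
W(X)<\frac4e\,w_{d-1}w_m&\text{if }3\le d\le n,\\[2pt]
W(X)<2w_{n-1}&\text{if }3\le d\le n-1.
\end{cases}
\]

We combine these with three known results. Let $d$ be the least anticanonical degree of a free rational curve on $X$.
\begin{enumerate}
\item[(i)] There is a minimal rational curve of degree $d$, so $2\le d\le n+1$ \cite[IV.2.10]{K}. If $d=n+1$, then $X\cong\PP^n$ \cite{CMS}.
\item[(ii)] Let $d=n\ge3$. If $X$ has Picard number one, then $c_1(X)^n\le2n^n$ \cite[Proposition 2.11]{LM}. Otherwise $X$ is the blow-up of $\PP^n$ along a smooth hypersurface of degree $\delta\in\{1,\dots,n\}$ in a hyperplane \cite{CD}. No stability is assumed here.
\item[(iii)] Let $X$ be K-semistable. If $c_1(X)^n=2n^n$, then $X$ is a quadric or $\PP^1\times\PP^{n-1}$. If $F\subset X$ is a submanifold of codimension $m$ with trivial normal bundle and $X$ has the same degree as $\PP^m\times F$, then $X\cong\PP^m\times F$ \cite[Theorems 1.1 and 1.4]{LM}.
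\end{enumerate}

\begin{proof}[Proof of Theorem \ref{gap}]
By (i) we have $2\le d\le n$. Note that $2n^n=n!\cdot2w_{n-1}$. We claim that $n!\,W(X)\le2n^n$, and that equality forces $n!\,W(X)=c_1(X)^n$.

If $d=2$, a minimal rational curve $f$ has trivial normal bundle and $\mathrm{Hom}(\PP^1,X)$ is smooth at $f$. Take a smooth locally closed subvariety $B$ through $f$ whose tangent space is complementary to $H^0(T_{\PP^1})$ in $H^0(f^*T_X)$. After shrinking $B$ the evaluation map $\PP^1\times B\to X$ is \'etale. Since $W(\PP^1)\le2$, the claim follows from (F) and its supplement.

If $3\le d\le n-1$, then (R-C) gives strict inequality.

If $d=n\ge3$, it suffices by (B-L) to check that $c_1(X)^n\le 2n^n$ for the blow-ups in (ii). There $-K_X=nH+D$, where $H$ is the pulled back hyperplane class and $D\cong\PP^{n-1}$ is the strict transform of the hyperplane. Since $-K_X|_D=\cO(n+1-\delta)$,
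\[
c_1(X)^n-n^n=\sum_{i=0}^{n-1}D\cdot(nH)^i\cdot(-K_X)^{n-1-i}=\sum_{i=0}^{n-1}n^i(n+1-\delta)^{n-1-i}\le n^n .
\]
This proves the claim, so $\cV(X)\le2n^n$ by (B-L). If equality holds, then $X$ is K-semistable of degree $2n^n$ and (iii) applies. Conversely, both manifolds are K\"ahler-Einstein of degree $2n^n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tower}]
We show by induction on $s$ that $W(X)\le\prod w_{n_i}$, with equality only for the product. This suffices by (B-L), because the product is K\"ahler-Einstein. The case $s=0$ is trivial. Let $B$ be a smooth Zariski open subset of $X_{s-1}$ over which $X\to X_{s-1}$ is smooth, and let $\cU$ be its preimage. A very general fiber $F$ and its images in the $X_i$ form a tower with dimensions $n_1,\dots,n_{s-1}$. So (F), with $m=n_s$, gives the inequality.

In case of equality $F\cong\prod_{i<s}\PP^{n_i}$ by induction, and the supplement to (F) applies. Thus $X$ is K-semistable with the same degree as $\PP^{n_s}\times F$, and (iii) concludes the proof.
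\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(a) Let $Z=\int e^{-f}\omega^n$ and $\mu=e^{-f}\omega^n/Z$. Then $\omega':=\Ric\mu\ge\omega$, so $\log\cV(\omega')\ge\int\log(\omega^n/\mu)\,d\mu=\log Z$.

(b) Scale $g$ so that its K\"ahler form is $2\pi\omega$ with $\omega\in c_1(X)$, and define $f$ by $e^{-f}\omega^n/n!=\mu_\omega$. The scalar curvature satisfies $R_g+\Delta f=2n$. Testing Perelman's functional \cite{P} with $f$ at scale $1/2$ and integrating by parts gives
\[
\nu(g)\le\int\Big(\tfrac12(R_g+|\nabla f|^2)+f-2n\Big)d\mu_\omega=\int f\,d\mu_\omega-n=\log\frac{\cV(\omega)}{n!\,e^n}.
\]

(c) By \cite{WZ} there is a soliton $\Ric\omega+dd^cf=\omega$, where $f=\langle\xi,x\rangle$ in moment coordinates and $\int_Pxe^{-\langle\xi,x\rangle}dx=0$. Apply (a) to it.
\end{proof}

\subsection{Proof of the Berezin-Lieb type inequality (B-L)}\label{sBL}

Let $k$ be so large that $-kK_X$ is base point free, and put $H_k=H^0(X,-kK_X)$ and $N=\dim H_k$. For a basis $s=(s_i)$ of $H_k$ and $\lambda\in\R^N$ set
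\[
\cL_s(\lambda):=-\log\int_X\Big(\sum_ie^{k\lambda_i}|s_i|^2\Big)^{-1/k},
\]
where the integrand is naturally a volume form. Berndtsson's theorem \cite{Be} says that $-\log\int_Xe^{-\phi_\zeta}$ is plurisubharmonic in $\zeta$ whenever $\phi_\zeta$ is a smooth family of metrics on $-K_X$ which is plurisubharmonic in all variables. Hence $\cL_s$ is convex, and its slope at infinity
\begin{equation}\label{slope}
L_s(\lambda):=\lim_{t\to\infty}\frac{\cL_s(t\lambda)}t=\sup_{t>0}\frac{\cL_s(t\lambda)-\cL_s(0)}t
\end{equation}
is finite, convex and positively homogeneous. Adding a constant to all $\lambda_i$ adds the same constant to $L_s(\lambda)$.

Moreover $L_s(\lambda)$ depends only on the filtration of $H_k$ by the spaces $\mathrm{span}\{s_i:\lambda_i\ge a\}$, $a\in\R$. Indeed, for two bases giving the same filtration the sums $\sum e^{kt\lambda_i}|s_i|^2$ are comparable, uniformly in $t\ge0$. We define
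\begin{equation}\label{hk}
h_k(X):=\inf_{s,\lambda}\Big(L_s(\lambda)+\log\sum_ie^{-\lambda_i}\Big),\qquad W(X):=\limsup_{k\to\infty}\frac{e^{h_k(X)}}{k^{n}} .
\end{equation}
Taking $\lambda=0$ gives $h_k(X)\le\log N$, and hence $n!\,W(X)\le c_1(X)^n$.

For the other inequality write $S(q)=-\sum q_i\log q_i$ for the entropy of a probability vector, and recall Gibbs' inequality
\begin{equation}\label{gibbs}
S(q)\le\sum q_i\lambda_i+\log\sum e^{-\lambda_i}.
\end{equation}
Fix $\omega$, write $\mu_\omega=\mu=e^{-\phi}$, and give $H_k$ the Hermitian form $\int|s|^2e^{-k\phi}d\mu$. By Gram-Schmidt it is enough to use orthonormal bases in \eqref{hk}. For such a basis let $\beta_k=\sum|s_i|^2e^{-k\phi}\mu$, and let $\mu_k$ be the probability measure proportional to $(\sum|s_i|^2)^{-1/k}$. Neither depends on the basis. By \cite{Bo,T}, $k^{-n}\beta_k\to\omega^n/n!$ uniformly, and therefore $\mu_k\to\mu$ uniformly. Convexity gives
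\begin{equation}\label{grad}
L_s(\lambda)\ge\sum q_i\lambda_i,\qquad q_i:=\frac{\partial\cL_s}{\partial\lambda_i}(0)=\int_X\frac{\mu_k}{\beta_k}\,|s_i|^2e^{-k\phi}d\mu ,
\end{equation}
and $q$ is a probability vector. Apply Jensen's inequality for $-x\log x$ to each of the probability measures $|s_i|^2e^{-k\phi}\mu$ and sum over $i$. Together with \eqref{gibbs} this yields
\[
L_s(\lambda)+\log\sum e^{-\lambda_i}\ge S(q)\ge\int_X\log\frac{\beta_k}{\mu_k}\,d\mu_k=\log\frac{k^n\cV(\omega)}{n!}+o(1),
\]
which proves (B-L).

The substitute for K-semistability is the Euler-Lagrange condition for \eqref{hk}. Call a basis \emph{adapted} to a complete flag $V_1\subset\dots\subset V_N=H_k$ if $s_1,\dots,s_l$ span $V_l$ for all $l$.

\begin{lem}\label{flag}
There are a complete flag in $H_k$ and a probability vector $0<p_1\le\dots\le p_N$ with $S(p)=h_k(X)$, such that $\sum p_i\nu_i\le L_s(\nu)$ for all adapted bases $s$ and all $\nu\in\R^N$.
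\end{lem}

\begin{proof}
Restrict \eqref{hk} to the compact set of orthonormal bases and to $\min\lambda_i=0$. The function to be minimized is lower semicontinuous by \eqref{slope}. By \eqref{grad} it is at least $\epsilon\max\lambda_i$ for some $\epsilon>0$, since the $q_i$ are positive and continuous in $s$. So a minimizer exists. Order it so that $\lambda_1\ge\dots\ge\lambda_N$, take the flag of its basis, and let $p_i$ be proportional to $e^{-\lambda_i}$.

Minimality along the ray through $\lambda$ gives $L_s(\lambda)=\sum p_i\lambda_i$, so the minimum equals $S(p)$. For every adapted basis $s$ the pair $(s,\lambda)$ defines the same filtration, and is thus a minimizer too. Since $L_s(\lambda+t\nu)\le L_s(\lambda)+tL_s(\nu)$ for $t>0$, we get $0\le tL_s(\nu)+\log\sum p_ie^{-t\nu_i}$. Now divide by $t$ and let $t\to0$.
\end{proof}

From now on $V_l$ and $p$ are those of Lemma \ref{flag}. Let $v$ be the vanishing order defined by giving weights $a_j\ge0$ to local holomorphic coordinates $\zeta_j$, and put $A(v)=\sum a_j$. The polydisc $\{|\zeta_j|^2\le\epsilon e^{-ta_j}\}$ has volume comparable to $e^{-tA(v)}$, and on it $|s_i|^2\le Ce^{-tv(s_i)}$. So $L_s(\nu)\le A(v)$ for $\nu_i=v(s_i)/k$. Hence every adapted basis satisfies
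\begin{equation}\label{val}
\sum p_i\,v(s_i)\le kA(v).
\end{equation}
The same holds if $v=\ord_E$ for a prime divisor $E$ over $X$ and $A(v)$ is its log discrepancy: integrate over a thin polydisc at a general point of $E$.

Suppose finally that $n!\,W(X)=c_1(X)^n$. Along a subsequence $\log N-S(p)\to0$, so $\sum|p_i-1/N|\to0$ by Pinsker's inequality. Any two filtrations have a common basis, so we may apply \eqref{val} to an adapted basis which is compatible with $\ord_E$. As $\ord_E(s_i)=O(k)$, we obtain
\[
\lim_k\frac1{kN}\sum\ord_E(s_i)\le A(\ord_E)
\]
for every $E$. This is the valuative criterion for K-semistability \cite{F2,Li}.

\subsection{Two lemmas on leading terms}

We will twice meet the following situation. Each $s\in H_k$ is expanded in terms labeled by a well-ordered set of indices $\alpha$, and the expansion depends holomorphically on a parameter in a connected manifold. For a subspace $V$, let $V^\alpha$ consist of the elements with no term of index below $\alpha$, and let $\ini_\alpha V$ be the space of their terms of index $\alpha$. We use two standard facts.
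\begin{enumerate}
\item[(A)] There is an adapted basis such that, for all $l$ and $\alpha$, exactly $\dim\ini_\alpha V_l$ of the sections $s_1,\dots,s_l$ have lowest index $\alpha$. This is again the existence of a common basis for two filtrations.
\item[(B)] $V_l^\alpha$ is the common kernel of linear forms which depend holomorphically on the parameter. Outside countably many proper analytic subsets all $V^\alpha_l$ have minimal dimension. At such a \emph{general} parameter, each element of $V_l^\alpha$ extends to a holomorphic family of elements of the nearby spaces $V_l^\alpha$.
\end{enumerate}
The first lemma is a linear analogue of the local LYM inequality in combinatorics.

\begin{lem}\label{ratio}
Let $D_i:M\to M'$ be linear maps between finite dimensional Hermitian spaces with $\sum D_i^*D_i=c\,\mathrm{Id}$ and $\sum D_iD_i^*=c'\,\mathrm{Id}$, where $c,c'>0$. If all $D_i$ map a subspace $U$ into a subspace $U'$, then $\dim U/\dim M\le\dim U'/\dim M'$.
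\end{lem}

\begin{proof}
Let $\Pi,\Pi'$ be the orthogonal projections onto $U,U'$. In Hilbert-Schmidt norms,
\[
c\dim U=\sum\|D_i\Pi\|^2=\sum\|\Pi'D_i\Pi\|^2\le\sum\|\Pi'D_i\|^2=c'\dim U'.
\]
Taking traces gives $c\dim M=c'\dim M'$.
\end{proof}

We apply it to spaces of polynomials with the Fock inner product, for which $\partial/\partial z_i$ is adjoint to multiplication by $z_i$. For example, the partial derivatives of forms of degree $j\ge1$ in $m$ variables satisfy the hypothesis with $c=j$ and $c'=j-1+m$.

The second lemma compares increasing weights with uniform ones. Given positive numbers $r_0,r_1,\dots$, put
\[
R(J)=\sum_{j\le J}r_j,\qquad \bar\jmath(J)=\frac1{R(J)}\sum_{j\le J}jr_j .
\]

\begin{lem}\label{ent}
Let $0<p_1\le\dots\le p_N$ be any probability vector and let $j_1,\dots,j_N\ge0$ be integers. Assume that the numbers $\pi_l(j):=\#\{i\le l:j_i=j\}/r_j$ satisfy
\[
1\ge\pi_l(0)\ge\pi_l(1)\ge\cdots\qquad\text{for all }l .
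\]
Then there are an interval $I\subset(0,1]$, a probability density $g$ on $I$ and a step function $J:I\to\{0,\dots,\max j_i\}$ such that
\[
N=\int_IR(J),\qquad \int_Ig\,\bar\jmath(J)\le\sum p_ij_i,\qquad S(p)\le\int_Ig\log R(J)-\int_Ig\log g .
\]
\end{lem}

Note that $\int_Ig\log g\ge0$, because $I$ has length at most one.

\begin{proof}
Let $I=(0,\pi_N(0)]$ and $J(\theta)=\max\{j:\pi_N(j)\ge\theta\}$. For $j\le J(\theta)$ let $l(\theta,j)$ be the least $l$ with $\pi_l(j)\ge\theta$, and put $\rho(\theta,j)=p_{l(\theta,j)}$. Give the set of these pairs $(\theta,j)$ the measure $r_j\,d\theta$. The set where $l(\theta,j)=l$ is $(\pi_{l-1}(j_l),\pi_l(j_l)]\times\{j_l\}$, which has measure one. This gives the formula for $N$. It also shows that $\rho$ is a probability density with entropy $S(p)$, under which $j$ has mean $\sum p_ij_i$.

Let $g(\theta)=\sum_jr_j\rho(\theta,j)$ be the marginal density. The conditional density $\rho(\theta,\cdot)/g(\theta)$ lives on a set of measure $R(J(\theta))$, so its entropy is at most $\log R(J(\theta))$. This gives the bound on $S(p)$. By hypothesis $l(\theta,j)$, and hence $\rho(\theta,j)$, is nondecreasing in $j$. By Chebyshev's sum inequality the conditional mean of $j$ is therefore at least $\bar\jmath(J(\theta))$.
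\end{proof}

Consider in particular $r_j=c\binom{j+m-1}{m-1}$. Then $\bar\jmath(J)=\frac m{m+1}J$ and
\[
R(J)=c\binom{J+m}m\le c\,w_mk^mY^m,\qquad Y:=\frac{J+m}{(m+1)k}.
\]
Since $m\int gY\le\frac1k\sum p_ij_i+\frac mk$, the lemma gives
\begin{equation}\label{simplex}
S(p)\le\log(c\,w_mk^m)+\frac1k\sum p_ij_i-m+\frac mk-\Delta,
\end{equation}
where $\Delta:=\int_I g\log g+m\int_I g\,(Y-1-\log Y)$ is a sum of two nonnegative terms.

\subsection{Proof of the fibration inequality (F)}\label{sF}

By Kodaira vanishing the spaces $H^0(F_b,-kK_{F_b})$, $b\in B$, form a vector bundle $\mathcal E$, say of rank $c$. We first spread a nearly optimal filtration of one fiber over an open set of fibers.

Fix $a\in\Q$ and a nonincreasing $\lambda\in\Q^c$. In the bundle of complete flags of $\mathcal E$, let $\Sigma(k,\lambda,a)$ be the set of flags whose adapted bases $\be$ satisfy $L_{\be}(\lambda)\le a$. This set is constructible. Indeed, by \eqref{slope} the condition means that $\int_0^\infty e^{at-\cL_{\be}(t\lambda)}dt=\infty$. Let $q$ be a common denominator of $a$ and the $\lambda_\kappa$, and substitute $t=-q\log|\zeta|^2$. The condition becomes the non-integrability of
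\[
\Big(\sum_\kappa\big|\zeta^{k(1+qa-q\lambda_\kappa)}\be_\kappa\big|^2\Big)^{-1/k}
\]
on $F_b\times\{|\zeta|<1\}$. This is read off from a log resolution, and simultaneous log resolutions exist over the strata of a finite algebraic stratification of the flag bundle.

There are countably many sets $\Sigma(k,\lambda,a)$. Let $F$ be the fiber over a point which avoids the images of all those that do not dominate $B$. Given $k$ and $\epsilon>0$, we can choose rational $\lambda$ and $a$ such that $\Sigma(k,\lambda,a)$ contains a flag over this point and
\begin{equation}\label{near}
a+\log\sum e^{-\lambda_\kappa}\le h_k(F)+\epsilon .
\end{equation}
Then $\Sigma(k,\lambda,a)$ dominates $B$, so it has a holomorphic section over some ball, with coordinates $z$. After shrinking the ball, \eqref{slope} gives a holomorphic frame $\be(z)$ of $\mathcal E$ with
\begin{equation}\label{frame}
\cL_{\be(z)}(t\lambda)\le at+C\qquad\text{for all $z$ and all }t\ge0 .
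\end{equation}

The pull-back to $\cU$ of $s\in H_k$ can be written $\sum_\kappa f_\kappa(z)\be_\kappa$. Given a base point $z_0$, let the term of index $(\kappa,j)$ of $s$ be the part of degree $j$ in $y$ of $f_\kappa(z_0+y)$. Order the indices by $k\lambda_\kappa+j$, and break ties by $\kappa$. Take $z_0$ general.

Let $s\in V_l^{\kappa,j}$ with $j\ge1$. Extend $s$ to a family as in (B) and differentiate with respect to the $i$th coordinate of the base point. We obtain $\dot s\in V_l$ such that $\dot s+\sum_{\kappa'}(\partial_if_{\kappa'})\be_{\kappa'}$ has no term below $(\kappa,j)$. So $-\dot s$ lies in $V_l^{\kappa,j-1}$, and its term of index $(\kappa,j-1)$ is $\partial_i$ of the term of index $(\kappa,j)$ of $s$. Thus all partial derivatives map $\ini_{\kappa,j}V_l$ into $\ini_{\kappa,j-1}V_l$. By Lemma \ref{ratio},
\begin{equation}\label{mono}
\dim\ini_{\kappa,j}V_l\Big/\binom{j+m-1}{m-1}\quad\text{is nonincreasing in $j$ and at most }1 .
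\end{equation}

Choose a basis as in (A), with lowest indices $(\kappa_i,j_i)$, and put $\nu_i=\lambda_{\kappa_i}+j_i/k$. For large $t$ we have
\[
\sum_i e^{kt\nu_i}|s_i|^2\le C\sum_\kappa e^{kt\lambda_\kappa}|\be_\kappa|^2\qquad\text{over }\{|z-z_0|^2\le e^{-t}\}.
\]
The fibers of $\cU\to X$ have bounded cardinality, so Fubini's theorem and \eqref{frame} give $\cL_s(t\nu)\le(a+m)t+C'$. By Lemma \ref{flag},
\begin{equation}\label{mean}
\sum_\kappa\bar p_\kappa\lambda_\kappa+\frac1k\sum_i p_ij_i\le a+m,\qquad\text{where }\bar p_\kappa:=\sum_{\kappa_i=\kappa}p_i .
\end{equation}
By \eqref{mono} we may apply \eqref{simplex}, with $1$ in place of $c$, to each of the probability vectors $(p_i/\bar p_\kappa)_{\kappa_i=\kappa}$. Average over $\kappa$ with the weights $\bar p_\kappa$, and then use \eqref{mean}, \eqref{gibbs} and \eqref{near}:
\begin{align*}
h_k(X)=S(p)&\le S(\bar p)+\log(w_mk^m)+\frac1k\sum p_ij_i-m+\frac mk\\
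&\le S(\bar p)-\sum\bar p_\kappa\lambda_\kappa+a+\log(w_mk^m)+\frac mk\\
&\le h_k(F)+\epsilon+\log(w_mk^m)+\frac mk .
\end{align*}
Letting $\epsilon\to0$ and then $k\to\infty$ proves (F).

For the supplement, repeat the argument with $\lambda=0$, $a=0$ and any frame, so that $\sum p_ij_i\le km$. Summing \eqref{mono} over $\kappa$ shows that \eqref{simplex} applies to the whole vector $p$, with $c\sim k^{n-m}c_1(F)^{n-m}/(n-m)!$ the rank of $\mathcal E$. The hypothesis on $W(X)$ forces $\Delta\to0$ along a subsequence. By Pinsker's inequality $g$, extended by zero, tends to $1$ in $L^1(0,1)$. Hence $|I|\to1$ and $Y\to1$ in measure. Also $Y$ is bounded, because nonzero elements of $H_k$ have multiplicity $O(k)$, uniformly on $X$. Therefore $N=\int_IR(J)\sim c\,w_mk^m$, which says that $c_1(X)^n=n!\,W(X)$.

\subsection{Proof of the rational curve inequality (R-C)}\label{sRC}

Let $f$ be a minimal rational curve of degree $3\le d\le n$. Near $f$ the space $\mathrm{Hom}(\PP^1,X)$ is smooth, with tangent space $H^0(f^*T_X)$, and consists of minimal rational curves. The subbundle $T^+=\cO(2)\oplus\cO(1)^{d-2}$ of $f^*T_X$ varies holomorphically with $f$. Put
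\[
N^+=T^+/T_{\PP^1}\cong\cO(1)^{d-2},\qquad N^0=f^*T_X/T^+\cong\cO^m .
\]
Over small discs in $\PP^1$ choose local biholomorphisms $\Psi(t,u,z)$ into $X$, where $u\in\mathbb C^{d-2}$ and $z\in\mathbb C^m$, such that $\Psi(t,0,0)=f(t)$ and $\partial_{u_i}\Psi(t,0,0)\in T^+$. Expand $\Psi^*s$ in powers of $u$ and $z$, using a local frame of $-kK_X$. Its term of index $(a,b)$ is the part of degree $a$ in $u$ and $b$ in $z$. Order $\mathbb Z^2$ first by $a+2b$, the weight used in \cite{LM}, and then by $a$.

A change of chart has the form $t'=t+\cdots$, $u'=G_1(t)u+\cdots$, $z'=G_2(t)z+\cdots$, where the dots have index greater than $(0,0)$, $(1,0)$ and $(0,1)$ respectively. Hence the lowest index $(a,b)$ of $s$ does not depend on the chart, and the lowest term is an element of
\[
M_{a,b}:=H^0\big(\PP^1,\cO(dk)\otimes \mathrm{Sym}^a(N^+)^*\otimes \mathrm{Sym}^b(N^0)^*\big).
\]
This space is zero for $a>dk$. Otherwise it is the space of polynomials which are homogeneous of degrees $dk-a$, $a$ and $b$ in $(x_0,x_1)$, $u$ and $z$ respectively. Its dimension is $P_aQ_b$, where
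\[
P_a=(dk-a+1)\binom{a+d-3}{d-3},\qquad Q_b=\binom{b+m-1}{m-1}.
\]

\subsubsection*{Differentiation}
Choose a chart which depends holomorphically on $f$, and take $f$ general. Let $s\in V_l^{a,b}$ and $\xi\in H^0(f^*T_X)$. Extend $s$ as in (B) and differentiate in the direction $\xi$. We obtain $\dot s\in V_l$ such that $\Psi^*\dot s+\tilde\xi(\Psi^*s)$ has no term below $(a,b)$. Here $\tilde\xi$ is a holomorphic vector field in the chart which equals $\xi$ along the curve.

Only three parts of $\tilde\xi$ lower the index: the part $\xi^0(t)\cdot\partial_z$, the part $\xi^+(t)\cdot\partial_u$, and the terms $\varphi(t)u_i\partial_{z_j}$. They shift it by
\[
(0,-1)<(-1,0)<(1,-1)
\]
respectively. So, as in section \ref{sF}, $\xi^0\cdot\partial_z$ maps $\ini_{a,b}V_l$ into $\ini_{a,b-1}V_l$. If $\xi\in H^0(T^+)$, then $\xi^0=0$, and so $\xi^+\cdot\partial_u$ maps $\ini_{a,b}V_l$ into $\ini_{a-1,b}V_l$.

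The maps $H^0(f^*T_X)\to H^0(N^0)$ and $H^0(T^+)\to H^0(N^+)$ are onto, so we obtain all the operators $\partial_{z_j}$ and $x_i\partial_{u_j}$. The second family satisfies the hypothesis of Lemma \ref{ratio} with $c=a(dk-a+2)$ and $c'=(dk-a+1)(a+d-3)$. Therefore
\begin{equation}\label{mono2}
\dim\ini_{a,b}V_l\,/\,(P_aQ_b)\quad\text{is nonincreasing in $a$ and in $b$, and at most }1 .
\end{equation}

\subsubsection*{The entropy estimate}
Choose a basis as in (A), with lowest indices $(a_i,b_i)$, and put
\[
j_i=\lfloor a_i/2\rfloor+b_i,\qquad r_j=\sum_{\lfloor a/2\rfloor+b=j}P_aQ_b .
\]
We check the hypothesis of Lemma \ref{ent} by an argument of Efron \cite{Ef}. The sequences $P$ and $Q$ are log-concave, and so is $P'_\alpha:=P_{2\alpha}+P_{2\alpha+1}$, where $P_a=0$ for $a>dk$. Let $\Lambda_j$ be the probability measure on $\{\alpha+b=j\}$ proportional to $P'_\alpha Q_b$. By \eqref{mono2}, $\pi_l(j)$ is the $\Lambda_j$-mean of a function of $(\alpha,b)$ which is at most one and nonincreasing in both variables.

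The ratio $Q_{j+1-\alpha}/Q_{j-\alpha}$ is nondecreasing in $\alpha$, so $\alpha$ is stochastically larger under $\Lambda_{j+1}$ than under $\Lambda_j$. By symmetry the same is true of $b$. Coupling the two laws of $\alpha$ by their quantiles, we pass from $\Lambda_j$ to $\Lambda_{j+1}$ without decreasing either coordinate. Hence $\pi_l(j+1)\le\pi_l(j)$, as required.

Now apply \eqref{val} with the weights $0,\frac12,1$ on $t,u,z$. This gives $\sum p_ij_i\le kA$, where $A=m+\frac d2-1$. Also $j_i=O(k)$, since $j_i$ is at most the multiplicity of $s_i$ at a point. For every $J$ and $T$ we have $R(J)(T-\bar\jmath(J))\le\sum_jr_j(T-j)_+$. By Riemann sums,
\[
k^{-n-1}\sum_jr_j(kx-j)_+\longrightarrow\Phi(x):=\int_{\R_+^{d-2}\times\R_+^m}(d-|y|)_+\big(x-\tfrac12|y|-|y'|\big)_+\,dy\,dy'
\]
locally uniformly in $x$, where $|\cdot|$ is the sum of the coordinates. For $x>0$ the function $\Phi$ is positive and increasing, and it is log-concave by Pr\'ekopa's theorem. Taking $T=\bar\jmath(J)+k$, we get from Lemma \ref{ent} and Jensen's inequality
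\[
h_k(X)-n\log k\le\int_Ig\log\Phi\Big(\frac{\bar\jmath(J)}k+1\Big)+o(1)\le\log\Phi(A+1)+o(1).
\]
To compute $\Phi(A+1)$, integrate out $y'$ and note that $\int(d-|y|)_+dy=w_{d-1}$. We find
\begin{equation}\label{beta}
W(X)\le w_{d-1}\,\mathbb E\,\frac{(m+\sigma/2)^{m+1}}{(m+1)!}=w_{d-1}w_m\,\mathbb E\Big(1+\frac{\sigma-2}{2m+2}\Big)^{m+1},
\end{equation}
where $\sigma=d-|y|$ is a random variable with density proportional to $\sigma(d-\sigma)^{d-3}$ on $[0,d]$.

\subsubsection*{The numerical estimate}
Let $\eta_j=\mathbb E(\sigma-2)^j$. The derivative of $\sigma^2(d-\sigma)^{d-2}$ is $d(2-\sigma)\sigma(d-\sigma)^{d-3}$, so integration by parts gives $\eta_1=0$ and
\[
(d+j)\eta_{j+1}=j\big(2(d-2)\eta_{j-1}+(d-4)\eta_j\big)\qquad(j\ge1).
\]
Define $\gamma_j$ by $\sum\gamma_jx^j/j!=e^{-2x}(1-x)^{-2}$. Then $\gamma_{j+1}=j(2\gamma_{j-1}+\gamma_j)$, and $\gamma_0,\dots,\gamma_4$ are $1,0,2,4,24$. Put $\tau=\frac{d-2}{d+1}$. As $|d-4|\le d-2$, induction gives $|\eta_j|\le\tau\gamma_j$ for $j\ge1$. Thus \eqref{beta} implies
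\[
W(X)\le w_{d-1}w_m(1+\tau C_m),\qquad C_m:=\sum_{j\ge2}\binom{m+1}j\frac{\gamma_j}{(2m+2)^j}.
\]
Since $1+C_m\le\sum\gamma_j2^{-j}/j!=4/e$, the first half of (R-C) follows.

For the second half let $m\ge2$. With $E_a=(1+1/a)^a$ we have $w_m=E_1\cdots E_m$, so we must show that
\begin{equation}\label{goal}
1+\tau C_m<\frac{2w_{n-1}}{w_{d-1}w_m}=\prod_{a=2}^m\frac{E_{a+d-2}}{E_a}.
\end{equation}
If $m=2$, then $C_2=\frac5{27}$ and \eqref{goal} reads $E_d>\frac83-\frac5{4(d+1)}$. The first four terms of the binomial expansion give $E_d\ge\frac83-\frac1d+\frac1{3d^2}$. This exceeds the required bound by $\frac{(3d-2)(d-2)}{12d^2(d+1)}>0$.

Let $m\ge3$. The derivative of $x\log(1+1/x)$ is at least $\frac1{2(x+1)^2}$, so
\[
\log\frac{E_{a+d-2}}{E_a}\ge\frac{d-2}{2(a+1)(a+d-1)}\ge\frac{2\tau}{(a+1)(a+2)},
\]
the last step being equivalent to $(a-2)(d-3)\ge0$. Summing over $a$, we see that the right side of \eqref{goal} is at least $1+\frac23\tau\frac{m-1}{m+2}$. It remains to check that $C_m<\frac23\cdot\frac{m-1}{m+2}$.

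For $m=3$ we have $C_3=\frac{115}{512}<\frac4{15}$. For $m\ge4$ the term $j=2$ of $C_m$ is $\frac m{4(m+1)}$, which is at most $\frac25\cdot\frac{m-1}{m+2}$ because $(3m+2)(m-4)\ge0$. For $j\ge3$,
\[
\frac{j!}{(m+1)^{j}}\binom{m+1}j\le\frac{m(m-1)}{(m+1)^2}\le\frac{m-1}{m+2},
\qquad\text{and}\qquad
\sum_{j\ge3}\frac{\gamma_j}{2^jj!}=\frac4e-\frac54<\frac14 .
\]
Since $\frac25+\frac14<\frac23$, this proves \eqref{goal}, and with it (R-C).

\begin{thebibliography}{99}
\bibitem{ALL} V. Apostolov, A. Lahdili, E. Legendre, \emph{From K\"ahler Ricci solitons to Calabi-Yau K\"ahler cones}, arXiv:2412.02564.
\bibitem{BB} R. J. Berman, B. Berndtsson, \emph{The projective space has maximal volume among all toric K\"ahler-Einstein manifolds}, arXiv:1112.4445.
\bibitem{Be} B. Berndtsson, \emph{Curvature of vector bundles associated to holomorphic fibrations}, Ann. of Math. 169 (2009).
\bibitem{BLXZ} H. Blum, Y. Liu, C. Xu, Z. Zhuang, \emph{The existence of the K\"ahler-Ricci soliton degeneration}, Forum Math. Pi 11 (2023).
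\bibitem{Bo} T. Bouche, \emph{Convergence de la m\'etrique de Fubini-Study d'un fibr\'e lin\'eaire positif}, Ann. Inst. Fourier 40 (1990).
\bibitem{CD} C. Casagrande, S. Druel, \emph{Locally unsplit families of rational curves of large anticanonical degree on Fano manifolds}, Int. Math. Res. Not. (2015).
\bibitem{CMS} K. Cho, Y. Miyaoka, N. I. Shepherd-Barron, \emph{Characterizations of projective space and applications to complex symplectic manifolds}, Adv. Stud. Pure Math. 35 (2002).
\bibitem{DS} R. Dervan, G. Sz\'ekelyhidi, \emph{The K\"ahler-Ricci flow and optimal degenerations}, J. Differential Geom. 116 (2020).
\bibitem{Ef} B. Efron, \emph{Increasing properties of P\'olya frequency functions}, Ann. Math. Statist. 36 (1965).
\bibitem{EKL} L. Ein, O. K\"uchle, R. Lazarsfeld, \emph{Local positivity of ample line bundles}, J. Differential Geom. 42 (1995).
\bibitem{F1} K. Fujita, \emph{Optimal bounds for the volumes of K\"ahler-Einstein Fano manifolds}, Amer. J. Math. 140 (2018).
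\bibitem{F2} K. Fujita, \emph{A valuative criterion for uniform K-stability of $\Q$-Fano varieties}, J. Reine Angew. Math. 751 (2019).
\bibitem{HL} J. Han, C. Li, \emph{Algebraic uniqueness of K\"ahler-Ricci flow limits and optimal degenerations of Fano varieties}, Geom. Topol. 28 (2024).
\bibitem{He} W. He, \emph{K\"ahler-Ricci soliton and $H$-functional}, Asian J. Math. 20 (2016).
\bibitem{Hi} T. Hisamoto, \emph{Quantization of the K\"ahler-Ricci flow and optimal destabilizer for a Fano manifold}, preprint.
\bibitem{K} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.
\bibitem{Li} C. Li, \emph{K-semistability is equivariant volume minimization}, Duke Math. J. 166 (2017).
\bibitem{LM} C. Li, M. Miao, \emph{On the volume of K-semistable Fano manifolds}, arXiv:2506.17420 (revised version).
\bibitem{LMZ} C. Li, M. Miao, K. Zhang, \emph{The sharp volume gap for K\"ahler manifolds with positive Ricci curvature}, arXiv:2608.08193.
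\bibitem{P} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.
\bibitem{T} G. Tian, \emph{On a set of polarized K\"ahler metrics on algebraic manifolds}, J. Differential Geom. 32 (1990).
\bibitem{WZ} X.-J. Wang, X. Zhu, \emph{K\"ahler-Ricci solitons on toric manifolds with positive first Chern class}, Adv. Math. 188 (2004).
\bibitem{Z} K. Zhang, \emph{On the optimal volume upper bound for K\"ahler manifolds with positive Ricci curvature} (with an appendix by Y. Liu), arXiv:2001.04169.
\end{thebibliography}

\end{document}
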